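# LIMITING LAW OF BROWNIAN MOTION PERTURBED BY A LONG-RANGE SELF-REPULSION

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a Brownian motion in $\mathbb R^d$ with law $W$, and let $V(x)=\lambda/(1+|x|^\alpha)$, where $1<\alpha<2$. We study the probabilities
$$Q_n=Z_n^{-1}\exp\Big\{-\sum_{0\le i<j<n}V(B_j-B_i)\Big\}\,W .$$
In every dimension and for every $\lambda>0$, we prove that $Q_n$ converges as $n\to\infty$, and we find the first two terms of $\log Z_n$. Under the limiting law the path escapes at a deterministic positive speed in a uniform direction. Its transverse fluctuations have order $t^{\alpha/2}$ and an explicit fractional Gaussian scaling limit. No small parameter is used.

**Key words and phrases:** penalization, polymer measure, long-range repulsion, uniqueness of Gibbs measures, fractional noise.

**AMS subject classifications:** 60F05, 60J65, 60K35, 82B41.

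## 1. Foreword and perspectives

Roynette, Vallois and Yor [14] weight Wiener measure by $\exp\{-\frac12\int_0^tV(B_s)ds\}$. They ask how fast the normalizing constant decays, and whether the normalized measures converge. Their answers rest on the Markov property.

Here one of their potentials acts between pairs of points of the path. The result is a self-repelling polymer, and the Markov property is lost. For such weights the convergence problem is hardest in dimensions two and three. We solve it for $1<\alpha<2$. In this range energy and entropy are both of order $n$, so neither is a perturbation of the other.

The repelling charges sit at integer times. We do not treat $\alpha\ge2$ or Edwards' model.

## 2. Introduction

**2.1** Fix $d\ge1$, $1<\alpha<2$ and $\lambda>0$. Let $(\mathcal F_t)$ be the filtration of $B$, and put
$$H_n=\sum_{0\le i<j<n}V(B_j-B_i),\qquad Z_n=W[e^{-H_n}].$$
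To describe the fluctuations, set
$$k(q)=e^{-\alpha|q|/2}\big[(1-e^{-|q|})^{-\alpha}-1\big],\qquad \Psi(\xi)=\int_{\mathbb R}k(q)\big[\cosh((1-\tfrac\alpha2)q)-\cos \xi q\big]dq,$$
and let $G$ be the function whose Fourier transform is $1/\Psi$.

**Theorem 2.1.** *There exist $f,v\in(0,\infty)$ and a probability $Q$ on $C(\mathbb R_+,\mathbb R^d)$ with the following properties.*

1. *For every $s$, $Q_n\to Q$ in total variation on $\mathcal F_s$. Moreover $Z_{n+1}/Z_n\to e^{-f}$, and the density of $Q$ on $\mathcal F_n$ is the martingale*
$$e^{fn-H_n}\int\exp\Big\{-\sum_{0\le i<n}\sum_{j\ge0}V(B_n-B_i+B'_j)\Big\}Q(dB').$$

2. *As $n\to\infty$,*
$$\log Z_n=-fn+\frac{\lambda v^{-\alpha}+o(1)}{(\alpha-1)(2-\alpha)}\,n^{2-\alpha}.$$

3. *$Q$-almost surely $B_t/t\to v\Theta$, where $\Theta$ is uniform on the unit sphere.*

4. *Let $d\ge2$. Condition $Q$ on $\Theta=e_1$, and let $Y$ be the projection of $B$ on $e_1^\perp$. Almost surely $|Y_t|=O(t^{\alpha/2+\varepsilon})$ for each $\varepsilon>0$. For $\psi\in C_c^\infty((0,\infty);e_1^\perp)$, the variable $t^{-\alpha/2}\int\psi(u/t)\cdot dY_u$ converges in law to a centered Gaussian variable with variance*
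$$\frac{(\alpha+1)v^{\alpha+2}}{\lambda}\iint\psi(u)\cdot\psi(u')\,(uu')^{\alpha/2-1}\,G\Big(\log\frac u{u'}\Big)du\,du'.\tag{2.1}$$

Since $\Psi(\xi)\sim c|\xi|^{\alpha-1}$ at infinity, the kernel in (2.1) has the diagonal singularity of fractional Gaussian noise with Hurst index $\alpha/2$.

**2.2 Earlier work.** The closest result is Najnudel's construction [12] of Edwards' measure on $C(\mathbb R_+,\mathbb R)$. It uses the Ray–Knight theorems and is one-dimensional. Infinite self-avoiding walks have been constructed for $d\ge5$ by the lace expansion [6], and in a half-space by renewal theory [8, 9]. Polymers pulled by an external force are treated in [7].

Power-law repulsion was studied non-rigorously in [2]. For the Coulomb potential in $\mathbb R^3$, Li and Mueller [10] determine the radius of the path up to logarithmic factors. The interactions in [13, 16] are of a different kind, since they decay with the time separation. We know of no published convergence theorem for a self-repelling Brownian path in the whole of $\mathbb R^2$ or $\mathbb R^3$ with neither an external force nor decay in time.

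**2.3 Method and plan.** Sections 3 to 6 show that the path is nearly straight, and has nearly constant speed, at every place and every scale. They use the unfolding of Hammersley and Welsh [5], in the zigzag form of Duminil-Copin and Hammond [4].

To compare two limit points, we exchange long initial segments of two paths. If the mean energy cost stays bounded, the two laws cannot be singular. This principle is classical in statistical mechanics; compare [3]. A plain exchange is not known to have bounded cost, and we correct it in two ways.

- We cancel its transverse part by rotating the later steps, as in the Mermin–Wagner argument [11]. The angles solve a nonlocal Dirichlet problem (Section 7).
- We average over the time of the exchange, with weights that give the longitudinal part a favourable sign (Section 8).

## 3. Preliminaries

Unless a subscript indicates otherwise, the constants $c,C>0$ depend only on $d,\alpha,\lambda$. Estimates involving powers of a length are meant for large lengths. A $\delta$-net of the unit sphere is taken to have at most $C\delta^{-d}$ points.

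**3.1 Weights.** Write $X_k=B_k$, $X_{ij}=X_j-X_i$ and $\xi_k=X_{k-1,k}$. Double subscripts denote increments of other processes too. The Brownian bridges between integer times are unaffected by the weight, so we study $X$. A path of length $n$ carries charges at times $0,\dots,n-1$.

We have $Z_{m+n}\le Z_mZ_n$. Forcing $\xi_k\cdot e_1\ge1$ for all $k$ gives $Z_n\ge e^{-Cn}$. Hence there is $f\in(0,\infty)$ such that
$$a_n:=\log Z_n+fn\quad\text{satisfies}\quad 0\le a_n\le fn,\qquad a_n=o(n).$$
Let $M$ be the measure on finite paths that equals $e^{fn-H_n}W$ on length $n$, where it has mass $e^{a_n}$. If a path is cut into pieces $\omega_p$, and $I\ge0$ is the energy between different pieces, then
$$M(d\omega)=e^{-I}\prod_pM(d\omega_p).\tag{3.1}$$

Call a path of length $n$ *tame* if $\sum|\xi_k|^2\le C_0n$. We choose $C_0$ so that the other paths have $M$-mass at most $e^{-n}$. A tame path satisfies $|X_{ij}|^2\le C_0n(j-i)$.

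We also write $V$ as a function of the distance. It satisfies $|\nabla V(x)|\le C(1+|x|)^{-\alpha-1}$ and
$$V(r)-V(r')\ge cR^{-\alpha-2}(r'^2-r^2),\qquad 0\le r\le r'\le R,\quad R\ge1.\tag{3.2}$$

If a map $T$ preserves $W$ and $\delta H=H_n\circ T-H_n$, then
$$Q_n[(F\circ T)\,e^{-\delta H}]=Q_n[F],\qquad\text{hence}\qquad Q_n(\delta H\le-u)\le e^{-u}.\tag{3.3}$$

**3.2 Reflections.** Given a unit vector $e$, write $x=e\cdot X$. Let $T_{p,q,e}$ reflect $\xi_{p+1},\dots,\xi_q$ in $e^\perp$. Call $p<q$ a *fall* of depth $D=x_p-x_q>0$ if $x_i\le x_p$ for $i\le q$ and $x_j\ge x_q$ for $j\ge p$. A pair maximizing $x_p-x_q>0$ is a fall.

Reflecting a fall adds $2De$ to the endpoint. It increases $|X_{ij}|^2$ by
$$\begin{cases}4(x_p-x_i)(x_p-x_j),&i\le p\le j\le q,\\ 4(x_i-x_q)(x_j-x_q),&p\le i\le q\le j,\\ 4D(x_p-x_i+x_j-x_q),&i\le p,\ q\le j,\end{cases}\tag{3.4}$$
and leaves the other distances unchanged. In particular it lowers the energy.

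We shall also use the following fact. If $\operatorname{dist}(z,\mathbb R_+\Theta)>D$, then some unit vector $e_0$ has $e_0\cdot\Theta\ge0$ and $e_0\cdot z<-D$.

**3.3 Bridges.** Suppose two families of charges lie on opposite sides of a hyperplane. Suppose each has at most $\rho r+1$ points within distance $r$ of it, for all $r$, and one of them has at most $m$ points. Ordering the points by distance bounds the mutual energy by
$$C+C\rho^\alpha m^{2-\alpha}.\tag{3.5}$$

A path of length $m$ is a *$\rho$-bridge* in direction $e$ if, for all $r\ge0$,
$$\#\{i\ge1:x_i\le r\}\le\rho r,\qquad \#\{i<m:x_i\ge x_m-r\}\le\rho r .$$
Then $x_m\ge m/\rho$, and it follows that concatenations of $\rho$-bridges are $\rho$-bridges. Concatenate $N$ of them, use (3.1) and (3.5), and let $N\to\infty$. Since $a_{Nm}=o(N)$,
$$M(\rho\text{-bridges of length }m)\le\exp\{C+C\rho^\alpha m^{2-\alpha}\}.\tag{3.6}$$

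A level $y$ is *$\rho$-good* for a path if $\#\{i:|x_i-y|\le r\}\le\rho r$ for all $r\ge0$. By the Hardy–Littlewood maximal inequality, the other levels of a path of length $n$ have Lebesgue measure at most $Cn/\rho$.

Let $y<y'$ be good levels. If the last time at which $x\le y$ precedes the first time at which $x\ge y'$, the piece between these times is a $\rho$-bridge.

## 4. The speed

Put $\kappa=(2-\alpha)/20$. Let $\mathcal T_n$ be the set of tame paths of length $n$ such that
$$\operatorname{dist}(X_{ij},\mathbb R_+e_1)\le3n^{1-\kappa}\quad\text{for all }i<j .$$

**Theorem 4.1.** *There exist $v>0$ and $\gamma\in(0,\kappa)$ such that, with $x=e_1\cdot X$,*
$$M\Big(\mathcal T_n\cap\big\{\max_i|x_i-vi|>n^{1-\gamma}\big\}\Big)\le\exp\{-n^{2-\alpha+\gamma}\}.$$

The proof needs three lemmas.

**Lemma 4.2.** $a_n\le n^{2-\alpha+o(1)}$.

**Proof of Lemma 4.2.** Fix $b\in(2-\alpha,1)$. We choose $\delta$ small, then $N$ large with $\delta N$ an integer, then $A$ large. Suppose that $n$ is the first integer with $a_n>An^b$. Then $An^b\le fn$, so $n\to\infty$ with $A$.

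a) Put $\ell=n/N$ and $u=A\ell^b$, and define $r$ by $\ell^2V(r)/9=4u/\delta$. Then $r^\alpha\asymp\delta\ell^2/u$, which tends to infinity with $A$.

Cut the path into $N$ nearly equal blocks, and each block into halves. If a block has diameter at most $r$, the energy between its halves is at least $4u/\delta$. By (3.1), the paths with at least $\delta N$ such blocks have mass at most $2^Ne^{2Nu-4Nu}\le1/4$. Thus the tame paths with fewer such blocks have mass at least $e^{a_n}/2$.

b) In each coordinate direction, keep reflecting the deepest fall as long as its depth exceeds $r/(100d^2)$. Tameness is preserved and bounds the endpoint by $Cn$. The procedure therefore stops after at most $K=C(1+n/r)$ reflections. Each fixed list of reflections preserves $W$, and the energy decreases. So the set $E$ of resulting paths has
$$M(E)\ge e^{a_n-CK\log n}.$$

c) Take $e=(1,\dots,1)/\sqrt d$. On $E$, the process $x=e\cdot X$ never decreases by more than $r/(100d)$, and it gains at least $r/(2d)$ over each block of diameter greater than $r$. Therefore
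$$x_j\ge\frac{\delta Nr}{4d}\quad\text{and}\quad x_n-x_{n-j}\ge\frac{\delta Nr}{4d}\qquad\text{for }j\ge3\delta n .$$
With $\rho=Cn/(\delta Nr)$, choose good levels in $[0,\delta Nr/(8d)]$ and in $[x_n-\delta Nr/(8d),x_n]$. Removing at most $3\delta n$ steps at each end leaves a $\rho$-bridge. By (3.1) and (3.6),
$$a_n\le CK\log n+2A(3\delta n)^b+C_\delta N^{2-\alpha-b}An^b .$$
Finally $K\le C_{\delta,N}(1+n^{1-2/\alpha}(An^b)^{1/\alpha})$, so $K\log n=o(An^b)$. Our order of choices makes the right side less than $An^b$, a contradiction. ∎

**Lemma 4.3.** *Let $\Theta=X_n/|X_n|$. With $Q_n$-probability at least $1-e^{-n^c}$, the path is tame and $\operatorname{dist}(X_{ij},\mathbb R_+\Theta)\le n^{1-2\kappa}$ for all $i<j$. Consequently $M(\mathcal T_n)\ge n^{-C}$.*

**Proof of Lemma 4.3.** Suppose a tame path violates the bound. For some $e$ in a $1/n$-net, we have $x_n\ge-C$, and there is a fall $(p,q)$ of depth $D\ge n^{1-2\kappa}/2$.

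Since $x_p+(x_n-x_q)=x_n+D$, we may suppose $x_p\ge D/3$; the other case is symmetric. By tameness, at least $cD^2/n$ charges before $p$, and as many between $p$ and $q$, lie below $x_p-D/6$. By (3.2) and (3.4), the reflection lowers the energy by at least
$$cn^{-\alpha-2}(D^3/n)^2\ge cn^{2-\alpha-12\kappa}.$$
Apply (3.3) and sum over $(p,q,e)$. The last assertion follows from rotation invariance, on requiring $|\Theta-e_1|\le1/n$. ∎

**Lemma 4.4.** *Put $\chi=\kappa(\alpha-1)/4$ and $U=L^{2-\alpha+\chi}$. Let $\Pi\le e^UM$ be a probability on $\bigcup_{L\le n\le2L}\mathcal T_n$. There is a number $u\ge L^{-o(1)}$ such that*
$$\Pi\big[\max_i|x_i-ui|\big]\le L^{1-c}.$$

**Proof of Lemma 4.4.** We cut the path into slabs and compare it with a concatenation of independent slabs. The concatenation would have too small an energy if the density of charge fluctuated.

Let $h=6L^{1-\kappa}$ and $S=\max_ix_i\le CL$. The steps, the decreases of $x$ and the transverse increments are all at most $h$.

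a) *A first bound.* Cut the path into time blocks of length $\lceil h\rceil$. By (3.1), Lemma 4.2 and Jensen's inequality, the mean energy between blocks is at most $U+L^{1+o(1)}h^{1-\alpha}$. Since $U\le Lh^{1-\alpha}$,
$$\Pi\Big[\sum_{i,j}(|x_{ij}|+h)^{-\alpha}\Big]\le L^{1+o(1)}h^{1-\alpha}.\tag{4.1}$$
Here and below the sums run over charges. By Cauchy–Schwarz on cells of width $h$, the sum is at least $ch^{1-\alpha}L^2/(S+2h)$. Hence $\Pi[S]\ge L^{1-o(1)}$, and
$$\rho:=\Pi[n]/\Pi[S]\in[c,L^{o(1)}].$$

b) *Cutting.* Fix $\ell\in[20h,L^{1-\kappa/4}]$. Take the levels $y+\ell\mathbb Z$, with $y$ uniform on $[0,\ell)$ and independent of the path. Write $E$ for the joint expectation.

For each level $z\in[0,S]$, cut at the first time that $x\ge z-2h$ and at the last time that $x\le z$. These cuts occur in increasing order. The piece between the two cuts of $z$ lies in $[z-3h,z+h]$. We call the piece between the second cut of $z$ and the first cut of $z+\ell$ a *crossing*. There are also at most two end pieces.

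The pieces of the first kind have mean total length at most $8hL/\ell$. Let $\Sigma$ be the sum of $a_{\rm length}$ over all pieces that are not crossings. By Lemma 4.2 and concavity,
$$E\Sigma\le L^{o(1)}(Lh^{2-\alpha}/\ell+L^{2-\alpha}).$$

Write the mean counting measure of the crossings as $\bar N\pi$, where $\pi$ is a probability. Then $\Pi[S]/\ell-1\le\bar N\le\Pi[S]/\ell$, and $g=d\pi/dM$ is bounded. Summing (3.1) over the possible cutting times gives
$$E\Big[e^{I-\Sigma}\prod_{\rm crossings}g\Big]\le e^U(CL)^{CL/\ell}.$$
By Jensen's inequality,
$$EI\le-\bar N\,\pi[\log g]+U+E\Sigma+C(L/\ell)\log L.\tag{4.2}$$

c) *Gluing.* Concatenate independent samples from $\pi$. Let $\mathcal I$ be the mean energy between the first and all the later ones. For $N$ samples, (3.1) gives
$$\pi^{\otimes N}\Big[e^{-I}\Big/\prod g\Big]\le(2L)^N\max_{n\le2LN}e^{a_n}.$$
Jensen's inequality and $a_n=o(n)$ yield $-\pi[\log g]\le\mathcal I+\log(2L)$.

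Each crossing traverses a slab of width $\ell-2h$. All its charges but the first lie inside that slab. Axial distances between different crossings can only decrease if we move each first charge to the bottom of its slab and stack the slabs without gaps.

The heights of the charges in a slab then have mean measure at most $\delta_0+\rho'dt$, where $\rho'=\Pi[n]/(\ell\bar N)$. Put $k_\ell(r)=\min(r,\ell)r^{-\alpha}$. By independence,
$$\mathcal I\le\lambda\rho'^2\int_0^\infty k_\ell+C(1+\rho').\tag{4.3}$$

d) *Comparison.* In the original path, two charges lie in different pieces whenever a level separates them and is more than $3h$ from both. If their axial distance is $r$, this has probability $\min((r-6h)_+,\ell)/\ell$. Their energy is at least $\lambda(r+2h)^{-\alpha}$, and
$$\min((r-6h)_+,\ell)\,(r+2h)^{-\alpha}\ge k_\ell(r+h)-Ch(r+h)^{-\alpha}.$$
Combining this with (4.1)–(4.3), we get
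$$\Pi\Big[\sum_{i,j}k_\ell(|x_{ij}|+h)\Big]\le2\rho^2\,\Pi[S]\int_0^\infty k_\ell+L^{o(1)}(Lh^{2-\alpha}+\ell U).\tag{4.4}$$
By (4.1), this also holds for $\ell<20h$.

e) *Positivity.* Average (4.4) over an exponential $\ell$ with mean $\ell_*=L^{1-\kappa/2}$. The values $\ell>L^{1-\kappa/4}$ contribute negligibly. The kernel becomes
$$K(r)=r^{1-\alpha}\int_0^1e^{-tr/\ell_*}dt,$$
which is completely monotone, with $K''(r)\asymp\min(r,\ell_*)r^{-\alpha-2}$. We have $K(r+h)=\int_0^\infty K''(b+h)(b-r)_+db$.

Let $\mu(y,b)$ count the charges with $x_i\in(y,y+b]$, and set
$$\Gamma(b)=\Pi\!\int\mu(y,b)^2dy-\rho^2b^2\,\Pi[S]=\Pi\!\int_{-h-b}^{S}(\mu(y,b)-\rho b)^2dy-\rho^2b^2(b+h).$$
Since $\sum_{i,j}(b-|x_{ij}|)_+=\int\mu(y,b)^2dy$, the averaged inequality gives
$$\int_0^\infty K''(b+h)\Gamma(b)\,db\le L^{o(1)}(Lh^{2-\alpha}+\ell_*U).$$
The two expressions for $\Gamma$ show that $\Gamma(b)\ge-C\rho^2b^2\min(b+h,L)$. Thus the negative part of the integral is at most $C\rho^2\ell_*L^{2-\alpha}$. Consequently some $b\in[\ell_*,2\ell_*]$ satisfies
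$$\Pi\!\int_{-h-b}^S\Big(\frac{\mu(y,b)}b-\rho\Big)^2dy\le L^{o(1)}\ell_*^{\alpha-2}(Lh^{2-\alpha}+\ell_*U)\le L^{1-c}.$$

Let $F(y)$ count the charges with $x_i\le y$. Then
$$F(y)\le b^{-1}\int_{-h-b}^y\mu(y',b)\,dy'\le F(y+b),\qquad F(x_i-2h)\le i\le F(x_i+h).$$
Cauchy–Schwarz now gives $\Pi[\max_i|i-\rho x_i|]\le L^{1-c}$, with a smaller $c$. Take $u=1/\rho$. ∎

**Proof of Theorem 4.1.** Call a subset of $\mathcal T_n$ *heavy* if its mass is at least $\exp\{-n^{2-\alpha+\chi/2}\}$. By Lemma 4.3 there is $v_n$ such that $E_n=\mathcal T_n\cap\{|x_n-v_nn|\le1\}$ is heavy.

Let $E\subset\mathcal T_{n'}$ be heavy, with $n\le n'\le2n$. Apply Lemma 4.4 to the equal mixture of $M(\cdot\,|E_n)$ and $M(\cdot\,|E)$. It gives $v_n\ge n^{-o(1)}$, and shows that $E$ contains a path with $\max_i|x_i-v_ni|\le Cn^{1-c}$.

Taking $E=E_{n'}$ gives $|v_{n'}-v_n|\le Cn^{-c}$. Hence $v_n=v+O(n^{-c})$ for some $v$, and the lower bound on $v_n$ forces $v>0$. If $\gamma<\min(c,\chi/2)$, the set in the theorem therefore cannot be heavy. ∎

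## 5. Estimates at every place and scale

**Theorem 5.1.** *With $\Theta=X_n/|X_n|$, for $0\le i<j\le n$ and $j-i\le m\le n$,*
$$Q_n\big(|X_{ij}-v(j-i)\Theta|>m^{1-\gamma/2}\big)\le Ce^{-m^c}.\tag{5.1}$$

We descend through the scales. Fix a time $s$, and put
$$\Delta_{ij}=\Delta_{ij}(m,s)=\max(m,\ j-i,\ |i-s|^{1/5}).$$
Let $\mathcal G_m$ be the event that, for all $i<j$,
$$\text{(A)}\ \ \operatorname{dist}(X_{ij},\mathbb R_+\Theta)\le\Delta_{ij}^{1-\kappa},\qquad\text{(B)}\ \ |X_{ij}-v(j-i)\Theta|\le\Delta_{ij}^{1-\gamma/2}.$$

**Lemma 5.2.** *Let $[i,i+2m]\subset[0,n]$ and $|i-s|\le(3m)^5$. For every set $E$ of paths of length $2m$,*
$$Q_n\big(\mathcal G_{2m},\ \text{the piece on }[i,i+2m]\text{ belongs to }E\big)\le\exp\{m^{2-\alpha+o(1)}\}\,M(E).$$

**Proof of Lemma 5.2.** a) Let $\mathcal B_k$ be the set of $\rho_0$-bridges of length $k$ with $|X_k|\le\rho_0k$. For a large constant $\rho_0$, we claim that
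$$M(\mathcal B_k)\ge\exp\{-k^{2-\alpha+o(1)}\}.\tag{5.2}$$

The paths of $\mathcal T_k$ with $\max_j|x_j-vj|\le k^{1-\gamma}$ have mass at least $k^{-C}$. Trim them at good levels in $[0,vk/8]$ and $[3vk/4,7vk/8]$. By (3.1) and Lemma 4.2, the bound (5.2) holds for some length $k'\in[k/2,k]$.

Repeat with $k-k'$ in place of $k$, and use single steps once the remainder is bounded. This writes $k$ as a sum of $O(\log k)$ such lengths. Each concatenation costs at most $Ck^{2-\alpha}$ by (3.5), which proves (5.2).

b) On $\mathcal G_{2m}$, choose $e$ in a fixed finite set with $v':=v\,e\cdot\Theta\ge v/2$. By (B),
$$x_j-x_i=v'(j-i)+o(m+|j-i|).$$
For a constant $\rho$, there are $\rho$-good levels
$$y\in x_i+v'm[-2,-1],\qquad y'\in x_i+v'm[3,4].$$
Indeed, radii $r\ge m$ are controlled by (B), and smaller radii involve only $O(m)$ points.

Let $p$ be the first time that $x\ge y$ and $q$ the last time that $x\le y'$. Then $[i,i+2m]\subset[p,q]\subset[i-3m,i+5m]$. Replace the piece on $[p,q]$ by any element of $\mathcal B_{q-p}$ in direction $e$. The energy between the three pieces increases by at most $Cm^{2-\alpha}$, for the following reasons.

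- The energy between the bridge and either side is bounded by (3.5).
- The $O(m^2)$ pairs $j<p$, $j'\ge q$ with $j'-j\le C_1m$ are now at distance at least $2m/\rho_0$.
- For the other such pairs the distance changes by $O(m)$. If $C_1$ is large, the total change is at most $Cm\sum_{l>C_1m}l^{-\alpha}$.

Fix $(p,q,e)$ and condition on the steps outside $[p,q]$. The conditional probability of the event, with this choice of $(p,q,e)$, is at most
$$\exp\{Cm^{2-\alpha}+a_{i-p}+a_{q-i-2m}\}\,M(E)/M(\mathcal B_{q-p}).$$
Sum over the $O(m^2)$ choices. ∎

The next lemma is deterministic. The path may be infinite.

**Lemma 5.3.** *Let $L$ be large, $1\le k\le L$, $D>0$ and $x=e\cdot X$. Suppose the length of the path is at least a large constant times $L$. With $\Delta_{ij}=\Delta_{ij}(L,s)$, assume:*

*(i) $|X_{ij}|\le4v\Delta_{ij}$ for all $i<j$; and if $j-i=\Delta_{ij}$, then $x_{ij}\ge0$ and $|X_{ij}|\ge v(j-i)/2$;*

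*(ii) $x_{sj}\le-D$ for some $j>s$;*

*(iii) $|x_{ij}|\le D/2$ whenever $0<j-i\le k$ and $|i-s|\le L^{9/2}$.*

*Then, for some $p<q$ within $L^5$ of $s$, the map $T_{p,q,e}$ lowers the energy by at least $ckD^2L^{-\alpha-1}-C$.*

**Proof of Lemma 5.3.** Maximize $x_p-x_q-L^{-3}|p-s|$ over $p<q$. By (i) and (ii) the maximum is attained, with
$$x_p-x_q\ge D,\qquad |p-s|\le CL^4,\qquad q-p\le CL.$$
Maximality gives $x_j\ge x_q$ for $j\ge p$, and $x_i\le x_p+L^{-3}|i-p|$ for $i\le q$. Also $x_i\le x_p$ for $i\le p-CL$, by (i).

Thus $(p,q)$ becomes a fall if we lower $O(L)$ points to the level $x_p$, each by $O(L^{-2})$. By (i), the sum of $|\nabla V|$ at each of these points is $O(L)$, both before and after the reflection. The modification therefore alters the energy difference by $O(1)$.

Suppose the path continues for $3C_1L$ steps after $q$, with $C_1$ large. Otherwise, argue symmetrically before $p$. For $j\in[q+C_1L,q+2C_1L]$ we have $x_j\ge x_p$, by (i). For $i\in[p,p+k]$ we have $i<q$ and $x_i-x_q\ge D/2$, by (iii).

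By (3.4), each of these $ckL$ squared distances increases by at least $2D^2$, and no distance decreases. Now apply (3.2) with $R=CL$. ∎

**Proof of Theorem 5.1.** For $n^{1-\gamma/4}\le m\le 2n$, Lemma 4.3 and Theorem 4.1, applied in the directions of a $1/n$-net, give $Q_n(\mathcal G_m^c)\le e^{-n^c}$. It suffices to prove that $Q_n(\mathcal G_{2m}\setminus\mathcal G_m)\le Ce^{-m^c}$ for smaller $m$. We can then sum over dyadic scales and take $s=i$.

On $\mathcal G_{2m}\setminus\mathcal G_m$, a violating pair $(i_0,j_0)$ has $j_0-i_0<2m$ and $|i_0-s|<(2m)^5$.

a) Apply Lemma 5.2 to the paths that are not tame, and to the exceptional set of Theorem 4.1 rotated to each direction of a $1/m$-net. Discarding probability $e^{-m^c}$, we may assume that no piece of length $2m$ within $(3m)^5$ of $s$ belongs to these sets.

By (A) at scale $2m$, each such piece lies in $\mathcal T_{2m}$ rotated to a net direction near $\Theta$. Hence $|X_{ij}-v(j-i)\Theta|\le Cm^{1-\gamma}$ on it, and (B) holds at scale $m$.

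b) Suppose (A) fails at $(i_0,j_0)$. Choose a unit vector $e_0$ with $e_0\cdot\Theta\ge0$ and $e_0\cdot X_{i_0j_0}<-m^{1-\kappa}$. Put $\eta=m^{-\kappa}/(8v)$. Let $e$ be a point of the net nearest to the direction of $e_0+\eta\Theta$.

We apply Lemma 5.3 with center $i_0$ and
$$D=m^{1-\kappa}/2,\qquad L=C_2m,\qquad k=cm^{1-2\kappa}.$$
Hypothesis (ii) holds because $|X_{i_0j_0}|\le3vm$, and (iii) follows from tameness.

For (i), note that $\Delta_{ij}(2m,s)\le2\Delta_{ij}(L,i_0)$. If $l=j-i=\Delta_{ij}(L,i_0)$ and $C_2$ is large, then
$$(e_0+\eta\Theta)\cdot X_{ij}\ge-(2l)^{1-\kappa}+\eta vl/2\ge\eta vl/4 .$$
This dominates the error $O(l/m)$ due to the net. The rest of (i) follows from (B).

Thus one of $m^C$ fixed reflections lowers the energy by $cm^{2-\alpha-4\kappa}$. By (3.3) this has probability at most $e^{-m^c}$. ∎

**Proof of point 2 of Theorem 2.1.** Let $I$ be the energy between the two halves of a path of length $2n$. By (5.1), under $Q_{2n}$,
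$$\frac I{n^{2-\alpha}}\longrightarrow c_*:=\lambda v^{-\alpha}\int_0^1\!\!\int_0^1(a+b)^{-\alpha}da\,db=\frac{\lambda v^{-\alpha}(2-2^{2-\alpha})}{(\alpha-1)(2-\alpha)}$$
in probability. The same holds under $Q_n\otimes Q_n$ conditioned on the two directions being within $1/n$ of each other, an event of probability at least $n^{-C}$.

By (3.1), $e^{2a_n-a_{2n}}=Q_{2n}[e^I]$ and $e^{a_{2n}-2a_n}=Q_n\otimes Q_n[e^{-I}]$. Bounding both expectations from below gives $2a_n-a_{2n}\sim c_*n^{2-\alpha}$. Therefore
$$a_n=\sum_{j\ge0}2^{-j-1}(2a_{2^jn}-a_{2^{j+1}n})\sim\frac{c_*\,n^{2-\alpha}}{2-2^{2-\alpha}}.\qquad∎$$

## 6. The limit points

Call a law $P$ on infinite paths *Gibbs* if the following holds for every $N$. Given $(\xi_k)_{k>N}$, the first $N$ steps have a density with respect to $W$ proportional to
$$\exp\Big\{-\sum_{i<N}\sum_{j>i}V(X_{ij})\Big\},$$
the series being almost surely finite. Then (3.3) holds under $P$ for $W$-preserving maps of finitely many steps. It also holds for a product of two Gibbs laws.

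By (5.1), the laws of $(\Theta,\xi_1,\xi_2,\dots)$ under $Q_n$ are tight. Any limit point $P$ is rotation invariant and satisfies (5.1). In particular $X_k/k\to v\Theta$ almost surely.

**Proposition 6.1.** *Let $P$ be a limit point.*

1. *$P$ is Gibbs, and along the subsequence the convergence holds in total variation on each $\mathcal F_N$.*
2. *Let $y$ be the projection of $X$ on $\Theta^\perp$. For every $b>\alpha/2$ and every $A$,*
$$P(|y_{ij}|>m^b)\le C_{b,A}\,m^{-A}\qquad\text{whenever }0<j-i\le m.\tag{6.1}$$

**Proof of Proposition 6.1.** 1) Let $\pi_J$ be the conditional kernel above with the sum restricted to $j<J$. It depends continuously, in total variation, on finitely many steps. The kernel of $Q_n$ is $\pi_n$.

By (5.1), the event that $|X_{Nj}|\ge v(j-N)/2$ for all charges $j\ge J_0$ has probability tending to $1$ as $J_0\to\infty$. This holds under $P$, and under $Q_n$ uniformly in $n$.

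On this event the normalizing constants are bounded below. The omitted sums are nonnegative, and tend to zero locally uniformly in the first $N$ steps. So $(\pi_J)$ is uniformly Cauchy in total variation there. Both assertions follow on letting first $n$ and then $J$ tend to infinity.

2) The bound (6.1) holds for $b=1-\gamma/2$. Suppose it holds for some $b<1$, and let $\alpha/2<b'<b$. Suppose $|y_{sj}|>m^{b'}$, where $j-s\le m$.

Put $\eta=m^{b'-1}/(8v)$. Take $e$ in a $1/m$-net, nearest to the direction of $-y_{sj}/|y_{sj}|+\eta\Theta$, and set
$$D=m^{b'}/2,\qquad L=Cm^{(1-b')/(1-b)},\qquad k=(D/4)^{1/b},$$
where $C$ ensures $L^{b-1}\le\eta v/4$.

We use union bounds in (5.1) and (6.1), at the scales $\Delta_{ij}(L,s)$, $m$ and $k$. Outside an event of probability smaller than any power of $m$, they give the hypotheses of Lemma 5.3, exactly as in step b) of the proof of Theorem 5.1. The energy gain is of order $m^{\theta}$, where
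$$\theta=\frac{b'}b+2b'-(\alpha+1)\frac{1-b'}{1-b}.$$
If $\theta>0$, then (3.3) gives (6.1) for $b'$.

At $b'=b$ we have $\theta=2b-\alpha$. By continuity in $(b,b')$, the infimum of the exponents satisfying (6.1) cannot exceed $\alpha/2$. ∎

Let $P_*$ be the law of the path after applying a uniformly chosen orthogonal map that sends $\Theta$ to $e_1$. Since $\Theta$ is tail measurable, $P_*$ is Gibbs. By rotation invariance it determines $P$.

## 7. Rotating the steps

**7.1 Notation.** From now on, $U=O(u)$ means that $\|U\|_{L^p}\le C_pu$ for every finite $p$. Set
$$\sigma=\tfrac1{10}\min(\gamma,\alpha-1,2-\alpha),\qquad\beta=\tfrac\alpha2+\tfrac\sigma4 .$$
Then $\frac{1+\sigma}2<\beta<1-\sigma$ and $0<2\beta-\alpha<\sigma$.

Interpolate $X$ linearly and write $X_u=(vu+z_u)e_1+y_u$, with $y_u\perp e_1$. Under $P_*$,
$$z_{ab}=O((b-a)^{1-2\sigma}),\qquad y_{ab}=O((b-a)^\beta),\qquad0\le a<b.\tag{7.1}$$
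In this section we assume only (7.1), and the constants may depend on those in (7.1).

For functions with values in $e_1^\perp$, put
$$q_{ab}(\tau,w)=(b-a)\int_a^b\tau\cdot w-\int_a^b\tau\cdot\int_a^bw,$$
$$\mathcal E(\tau,w)=\frac{\alpha\lambda}{v^{\alpha+2}}\iint_{0<a<b}\frac{q_{ab}(\tau,w)}{(b-a)^{\alpha+2}}\,da\,db .$$
Note that $q_{ab}$ is the integral of $(\tau(u)-\tau(u'))\cdot(w(u)-w(u'))$ over $a<u<u'<b$. So, when the integrals converge absolutely, Fubini's theorem gives
$$\mathcal E(\tau,w)=\frac{\lambda v^{-\alpha-2}}{\alpha+1}\int_0^\infty w\cdot\mathcal L\tau,\tag{7.2}$$
where
$$\mathcal L\tau(u)=\int_0^\infty J(u,u')(\tau(u)-\tau(u'))\,du',\qquad J(u,u')=|u-u'|^{-\alpha}-\max(u,u')^{-\alpha}.$$

Let $s\ge0$ be an integer and $A\le1$. A *field of size $A$ at $s$* is a random function $\tau$ that vanishes on $[0,s]$, is $C^1$ on $(s,\infty)$, and satisfies
$$|\tau(s+r)|+r|\tau'(s+r)|=O(Ar^{\beta-1}),\qquad r>0.\tag{7.3}$$
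We also require this quantity to be $O(A'r^{\beta-1-\sigma})$ for $r\ge1$, for some finite $A'$.

Suppose $\int_a^bw=O((b-a)^\beta)$ for all $a<b$. This holds for $\dot y$ and for every field. Let $b>s$, $l=b-a$ and $r=\max(l,b-s)$. If $b-s>2l$, we may subtract $\tau(b)$ from $\tau$ without changing $q_{ab}$. In both cases an integration by parts gives
$$q_{ab}(\tau,w)=O(A\,l^{2+\beta}r^{\beta-2}).\tag{7.4}$$
The additional decay improves this by a factor $r^{-\sigma}$ for $r\ge1$, with a constant depending on $A'$. Hence $\mathcal E(\tau,w)$ converges absolutely in $L^1$.

Write $w^N(u)=w(u)\phi(u/N)$, where $\phi$ is a fixed smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $N>2s$, the field $\tau^N$ satisfies (7.3) uniformly in $N$. By dominated convergence, truncating one or both arguments changes $\mathcal E(\tau,w)$ by an amount that tends to zero in $L^1$ as $N\to\infty$.

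**7.2 The cost of a twist.** For $\theta\perp e_1$, let $R(\theta)=\exp(\theta e_1^T-e_1\theta^T)$. To *twist* a path by $\tau$ is to replace each $\xi_k$ by $R(\theta_k)\xi_k$, where $\theta_k=v^{-1}\int_{k-1}^k\tau$.

**Lemma 7.1.** *Twisting by a field of size $A$ with bounded support changes the energy by*
$$\mathcal E(\tau,\dot y)+\tfrac12\mathcal E(\tau,\tau)+O(A).$$
*The constants depend only on those in (7.1) and (7.3).*

**Proof of Lemma 7.1.** Fix $i<j$ with $j>s$, and put
$$m=j-i,\qquad r=\max(m,j-s),\qquad\omega=Amr^{\beta-2}\le m^{\beta-1}.$$
Let $\theta_*=\theta_j$ if $j-s>2m$, and $\theta_*=0$ otherwise. Rotating the new increment by $R(-\theta_*)$ does not alter its length. Put $\vartheta_k=\theta_k-\theta_*$ and $t_k=|\theta_k|+|\theta_*|$.

Expand $R(-\theta_*)R(\theta_k)$ to second order. The commutator term annihilates $e_1$ and has range in $e_1^\perp$. So a step with components $(\zeta_k,\eta_k)\in\mathbb R\times e_1^\perp$ changes by
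$$\big(-\vartheta_k\cdot\eta_k-\tfrac12|\vartheta_k|^2\zeta_k,\ \ \zeta_k\vartheta_k\big),$$
with errors at most $Ct_k^2|\vartheta_k||\xi_k|$ and $Ct_k|\vartheta_k||\xi_k|$ in the two components. The coefficients satisfy the following bounds.

- If $j-s>2m$, then $t_k=O(m^{\beta-1})$, $\vartheta_k=O(\omega)$ and $\vartheta_{k+1}-\vartheta_k=O(\omega/m)$.
- Otherwise, for $k>s$, we have $t_k=|\vartheta_k|=O(A(k-s)^{\beta-1})$ and $\vartheta_{k+1}-\vartheta_k=O(A(k-s)^{\beta-2})$.

Sum over $i<k\le j$, using summation by parts, (7.1) and Hölder's inequality. In either case the two components of $X_{ij}$ change by
$$\delta x=-\sum\big(\vartheta_k\cdot\eta_k+\tfrac v2|\vartheta_k|^2\big)+O(\omega m^{\beta-\sigma})=O(\omega m^\beta),$$
$$\delta y=v\sum\vartheta_k+O(\omega m^{1-\sigma})=O(\omega m).$$
Consequently
$$\begin{aligned}\delta|X_{ij}|^2&=2vm\,\delta x+2y_{ij}\cdot\delta y+|\delta y|^2+O(\omega m^{1+\beta-\sigma})\\&=-2q_{ij}(\tau,\dot y)-q_{ij}(\tau,\tau)+O(\omega m^{1+\beta-\sigma}).\end{aligned}\tag{7.5}$$
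In the second line we replaced the step function $v\theta_k$ by $\tau$. The cost is $O(m\omega)$ in the first case and $O(Am)$ in the second, and both fit within the error. The same bounds hold for the effect of moving $(i,j)$ to any $(a,b)\in[i,i+1]\times[j-1,j]$.

Outside an event of probability smaller than any power of $m$, the old and new increments are within $m^{1-\sigma}$ of $vme_1$. There
$$\delta V=-\tfrac12\alpha\lambda(vm)^{-\alpha-2}\big(1+O(m^{-\sigma})\big)\,\delta|X_{ij}|^2 .$$
On the exceptional event, and for bounded $m$, we use $|\delta V|\le C(|\delta x|+|\delta y|)$ and (7.4).

Thus $\delta V$ equals the contribution of the cell $[i,i+1]\times[j-1,j]$ to $\mathcal E(\tau,\dot y)+\frac12\mathcal E(\tau,\tau)$, up to an error $O(Am^{\beta-\alpha-\sigma}r^{\beta-2})$. Summing the errors over $j$ gives $O(Am^{2\beta-\alpha-\sigma-1})$, which is summable in $m$. ∎

**7.3 A Dirichlet problem.** Substituting $\tau(u)=u^{\alpha/2-1}g(\log u)$ gives
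$$\mathcal L\tau(u)=u^{-\alpha/2}\mathcal Ag(\log u),\qquad\mathcal Ag(p)=\Psi(0)g(p)+\int k(q)\big(g(p)-g(p+q)\big)dq.\tag{7.6}$$
So $-\mathcal A$ generates a symmetric Lévy process with jump density $k$, killed at rate $\Psi(0)>0$. Its Green function is $G$.

The binomial series writes $k$ as a positive sum of exponentials in $|q|$. Hence $\Psi$ is a complete Bernstein function of $\xi^2$. The reciprocal of such a function is a Stieltjes function [15, Theorem 7.3].

Moreover $\Psi$ is analytic and positive for $\xi^2>-(1-\alpha/2)^2$. Therefore $G$ is a positive mixture of the functions $e^{-b|p|}$ with $b\ge1-\alpha/2$. In particular $G$ decreases in $|p|$, and $|pG'(p)|\le CG(p/2)$.

Since $\Psi(\xi)\asymp(1+|\xi|)^{\alpha-1}$, testing against a Fejér kernel gives $\int_{-r}^rG\le Cr^{\alpha-1}$. Altogether,
$$G(p)+|pG'(p)|\le C|p|^{\alpha-2}e^{-2\sigma|p|}.\tag{7.7}$$

**Lemma 7.2.** *Let $s\ge1$ and $\eta=\dot y\,1_{[0,s]}$. There is a field $\tau$ of size $1$ at $s$, which is a linear function of $\eta$, such that $\mathcal L(\eta+\tau)=0$ on $(s,\infty)$. The constants in (7.3) do not depend on $s$.*

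**Proof of Lemma 7.2.** We use only the bound on $y$ in (7.1), so by scaling we may take $s=1$. After an integration by parts, the equation reads
$$\mathcal L\tau(u)=\int_0^1J(u,u')\,dy_{u'}=\alpha\int_0^1(u-u')^{-\alpha-1}(y_1-y_{u'})\,du',\qquad u>1 .$$
In the variables of (7.6), it becomes $\mathcal Ag=F$ on $(0,\infty)$ with $g=0$ elsewhere, where
$$|F(p)|+p|F'(p)|=O(p^{\beta-\alpha}e^{-p}).$$

Start the killed Lévy process from the vector measure $F(p)dp$. Let $g$ be its occupation density before it leaves $(0,\infty)$. Then $|g|\le G*|F|$, so (7.7) gives $g(p)=O(p^{\beta-1}e^{-\sigma p})$.

Points are polar for this process, because $\int d\xi/\Psi(\xi)=\infty$ [1, Section II.5]. It therefore leaves $(0,\infty)$ by a jump. By the compensation formula, its exit density at $p'<0$ is
$$F_-(p')=\int_0^\infty g(p)k(p-p')\,dp=O(|p'|^{\beta-\alpha}e^{-|p'|}).$$
The strong Markov property gives $g=G*(F-F_-)$. Hence $\mathcal Ag=F$ on $(0,\infty)$.

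To differentiate this convolution at $p>0$, split it with a smooth cutoff of radius $\min(p,1)/2$ around $p$. Put the derivative on the cut-off $F$ in the near part, and on $G$ in the far part. By (7.7), both parts are $O(p^{\beta-2}e^{-\sigma p})$.

The same estimates hold pathwise with a random constant, so $g$ is $C^1$ on $(0,\infty)$. Returning to $\tau$ gives (7.3) and the additional decay. ∎

## 8. Uniqueness of the limit, and its fluctuations

**Proposition 8.1.** *Two Gibbs laws $P,P'$ that satisfy (7.1) cannot be mutually singular.*

**Proof of Proposition 8.1.** Work under $P\otimes P'$, with expectation $E$, and write $\bar X=X'-X=\bar ze_1+\bar y$. Constants may depend on those in (7.1).

a) *The exchange.* Fix $s\ge1$ and exchange the first $s$ steps of the two paths. Only pairs $i<s<j$ contribute to the change of total energy. Each contributes
$$-\int_0^1\!\!\int_0^1\nabla^2V(X_{ij}+t\bar X_{is}+t'\bar X_{sj})[\bar X_{is},\bar X_{sj}]\,dt\,dt',$$
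as long as the argument stays away from $0$.

Put $m=j-i$. Outside an event of probability smaller than any power of $m$, the argument is within $m^{1-\sigma}$ of $vme_1$. The Hessian is then
$$\lambda(vm)^{-\alpha-2}\big[\alpha(\alpha+1)e_1e_1^T-\alpha(1-e_1e_1^T)\big],$$
up to an error of norm at most $Cm^{-\alpha-2-\sigma}$. The exceptional events and the bounded values of $m$ contribute $O(1)$ in all.

For $m\ge2$, let $c_m(\theta)=(m-1)^{-\theta}-2m^{-\theta}+(m+1)^{-\theta}$, and define
$$A_s=\sum_{i<s<j}c_{j-i}(\alpha)\,\bar z_{is}\bar z_{sj},\qquad R_s=\sum_{i<s<j}(j-i)^{-\alpha-2-\sigma}|\bar X_{is}||\bar X_{sj}| .$$
Let $\eta^-$ and $\eta^+$ be the restrictions of the derivative of $\bar y$ to $[0,s]$ and to $(s,\infty)$. Then $q_{ab}(\eta^-,\eta^+)=-\bar y_{as}\cdot\bar y_{sb}$ for $a<s<b$. Replacing the transverse sum by an integral costs $O(\sum_mm^{\beta-\alpha-1})=O(1)$.

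The exchange therefore changes the energy by
$$-\lambda v^{-\alpha-2}A_s-\mathcal E(\eta^-,\eta^+),\tag{8.1}$$
with an error at most $CR_s+O(1)$.

b) *The correction.* Let $\tau$ be the field that Lemma 7.2 associates with $\eta^-$. After the exchange, twist the first path by $\tau^N$ and the second by $-\tau^N$. The rotations act after time $s$ and depend only on the steps up to time $s$. So the combined map $T_s$ preserves $W\otimes W$.

The exchanged paths still satisfy (7.1). The transverse derivative of the first minus that of the second is $\eta^--\eta^+$. By Lemma 7.1, the twists cost
$$\mathcal E(\tau^N,\eta^--\eta^+)+\mathcal E(\tau^N,\tau^N)+O(1).$$
Together with the last term of (8.1), the $\mathcal E$-terms add up to $\mathcal E(\eta^-+\tau^N,\tau^N-\eta^+)$.

As $N\to\infty$, this tends in $L^1$ to $\mathcal E(\eta^-+\tau,\tau-\eta^+)$. For the terms containing $\eta^-$, dominated convergence applies because only $a<s$ contributes.

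The limit is zero. Indeed $\tau-\eta^+$ is supported in $(s,\infty)$, where $\mathcal L(\eta^-+\tau)=0$, and we can apply (7.2) to its truncations. The integrals converge absolutely near $s$ because $2\beta>\alpha$.

Choosing $N=N(s)$ large, we conclude that the energy change $\delta_sH$ of $T_s$ satisfies
$$0\le E\,\delta_sH\le C-\lambda v^{-\alpha-2}EA_s+C\,ER_s .\tag{8.2}$$
The lower bound comes from (3.3) and Jensen's inequality.

c) *Averaging the main term.* For $S\ge1$, set
$$w_s=\frac S{(s+S)(s+S+1)},\qquad\zeta_k=\frac{\sqrt S\,\bar z_{k-1,k}}{k+S},\qquad\hat z_{ij}=\sum_{i<k\le j}\zeta_k,$$
$$\mathcal D=\sum_{i<j}(j-i)^{-\alpha-1}E\hat z_{ij}^2 .$$
Then $\sum_{s\ge0}w_s=1$, and $\sum_kE\zeta_k^2\le C$ uniformly in $S$. Since $\|\zeta_k\|_2\le C\sqrt S/(k+S)$ and $\alpha>1$, the quantity $\mathcal D$ is finite and the sums below converge absolutely.

For $1\le k<l$, telescoping gives
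$$\sum_{0\le i<k,\ j\ge l}c_{j-i}(\theta)=(l-k)^{-\theta}-l^{-\theta},\qquad\sum_{k\le s<l}w_s=\frac{S(l-k)}{(k+S)(l+S)} .$$
We use the first identity with $\theta=\alpha$, and then with $\theta=\alpha-1$:
$$\begin{aligned}\sum_sw_sA_s&=\sum_{k<l}\zeta_k\zeta_l\big[(l-k)^{1-\alpha}-l^{1-\alpha}+kl^{-\alpha}\big]\\&\ge\frac12\sum_{j-i\ge2}c_{j-i}(\alpha-1)\,\hat z_{ij}^2+\frac12\sum_{k,l}\frac{k\zeta_k\,l\zeta_l}{\max(k,l)^{\alpha+1}}-C\sum_k\zeta_k^2 .\end{aligned}$$
A positive decreasing function of $\max(k,l)$ is a positive semidefinite kernel. Hence
$$\sum_sw_sEA_s\ge c\mathcal D-C.\tag{8.3}$$

d) *Averaging the error.* We use
$$2|\bar X_{is}||\bar X_{sj}|\le\frac{j+S}{s+S}|\bar X_{is}|^2+\frac{s+S}{j+S}|\bar X_{sj}|^2 .$$
Sum the first term over $j$, using $s-i\le s$. Sum the second over $i$, using $\min(1,\frac s{j-s})\le2\frac{s+S}{j+S}$. This gives
$$\sum_sw_sR_s\le C\sum_{i<j}w_j(j-i)^{-\alpha-1-\sigma}|\bar X_{ij}|^2 .$$
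The transverse part of this sum has bounded expectation, since $2\beta-\alpha<\sigma$.

For the longitudinal part, summation by parts gives $\sqrt S\,\bar z_{ij}=(i+1+S)\hat z_{ij}+\sum_{i<k<j}\hat z_{kj}$. Hence
$$w_j\bar z_{ij}^2\le2\hat z_{ij}^2+\frac2{j-i}\sum_{i<k<j}\hat z_{kj}^2 .$$
Therefore, for every $\varepsilon>0$,
$$\sum_sw_sER_s\le C+C\sum_{i<j}(j-i)^{-\alpha-1-\sigma}E\hat z_{ij}^2\le\varepsilon\mathcal D+C_\varepsilon .\tag{8.4}$$
In the last step, the terms with bounded $j-i$ are controlled by $\sum_k E\zeta_k^2$.

e) *Conclusion.* By (8.2)–(8.4), $\sum_{s\ge1}w_sE\,\delta_sH\le C$ uniformly in $S$. The terms are nonnegative, and each $w_s$ tends to $0$ as $S\to\infty$. So $E\,\delta_sH\le2C$ for arbitrarily large $s$.

By (3.3), the negative part of $\delta_sH$ has mean at most $1$. For these $s$ we therefore have $\delta_sH\le K$ with probability at least $3/4$, where $K=4(2C+1)$.

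Suppose that $P$ and $P'$ are singular. For each $\varepsilon>0$ there is an event $\Lambda$, depending on finitely many steps, with $P(\Lambda^c)\le\varepsilon$ and $P'(\Lambda)\le\varepsilon$. Take $s$ as above and beyond these steps. By (3.3),
$$\varepsilon^2\ge P\otimes P'(\Lambda^c\times\Lambda)=E\big[1_{\Lambda\times\Lambda^c}\,e^{-\delta_sH}\big]\ge(3/4-2\varepsilon)e^{-K}.$$
This is false for small $\varepsilon$. ∎

**Proof of points 1 and 3 of Theorem 2.1.** Let $P,P'$ be limit points, and suppose $P_*\ne P'_*$. These two laws have the same conditional kernels. Hence, for every $N$, the density $dP_*/d(P_*+P'_*)$ is a function of $(\xi_k)_{k>N}$.

It follows that the normalized measures $(P_*-P'_*)^+$ and $(P_*-P'_*)^-$ are Gibbs. They satisfy (7.1), since they are bounded by multiples of $P_*$ and $P'_*$. They are also mutually singular, which contradicts Proposition 8.1.

So there is a single limit point $Q$. Proposition 6.1 gives the convergence in total variation, and (5.1) gives point 3.

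The density of $Q_{n+N}$ on $\mathcal F_n$ is
$$\frac{Z_N}{Z_{n+N}}\,e^{-H_n}\int\exp\Big\{-\sum_{i<n}\sum_{j<N}V(B_n-B_i+B_j')\Big\}Q_N(dB').$$
The integral is at most $1$. Since (5.1) controls the tail of the sum, it converges to the positive integral in point 1. The density has mean one, so $Z_{n+N}/Z_N$ converges. By the definition of $f$, its limit is $e^{-fn}$. ∎

**Proof of point 4 of Theorem 2.1.** The conditioned law is $Q_*$. The almost sure bound follows from (6.1) and the Borel–Cantelli lemma.

Given $\psi$, set
$$\tau(u)=\frac{(\alpha+1)v^{\alpha+2}}\lambda\int_0^\infty(uu')^{\alpha/2-1}G\Big(\log\frac u{u'}\Big)\psi(u')\,du',\qquad\tau_t(u)=t^{\alpha/2-1}\tau(u/t).$$
By (7.7), $\tau_t$ is a field of size $t^{-\sigma/4}$ at $0$. By (7.2) and (7.6),
$$\mathcal E(\tau_t,\dot y)=t^{-\alpha/2}\int\psi(u/t)\cdot dy_u=:\Gamma_t,\qquad\mathcal E(\tau_t,\tau_t)=\varsigma^2,$$
where $\varsigma^2$ is the quantity (2.1).

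For real $b$, twist by $b\tau_t^N$, with $N=N(t)$ large enough. By Lemma 7.1, the energy change is
$$\delta_b=b\Gamma_t+b^2\varsigma^2/2+o(1)\quad\text{in }L^1 .$$
By (3.3), $Q_*[e^{-\delta_b}]=1$. Taking $b=\pm1$ shows that $(\Gamma_t)$ is tight.

The twists with parameters $b$ and $-b$ are inverse to each other. So (3.3) also gives
$$Q_*[e^{-\delta_b};\ \delta_b<-K]=Q_*(\delta_{-b}>K),$$
and the variables $e^{-\delta_b}$ are uniformly integrable as $t\to\infty$. Every limit point $\Gamma$ of $\Gamma_t$ therefore satisfies $E[e^{-b\Gamma}]=e^{b^2\varsigma^2/2}$ for all $b$. Hence $\Gamma$ is centered Gaussian with variance $\varsigma^2$.

Finally, $Y-y$ consists of Brownian bridges on unit intervals. An integration by parts shows that replacing $y$ by $Y$ changes $\Gamma_t$ by $O(t^{-\alpha/2})$. ∎
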